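\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ed}{{\rm d}}
\newcommand{\w}{\wedge}
\newcommand{\lhk}{\mathbin{\lrcorner}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcl}{\mathcal L}
\newcommand{\mcp}{\mathcal P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Coassociative Cones Whose Links Are Connected Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $n$, the connected sum of $n$ copies of $S^1\times S^2$ is the link of a coassociative cone in $\R^7$ with an isolated singularity. Equivalently, it embeds as a Lagrangian submanifold of the nearly K\"ahler $6$-sphere. So the link of an isolated coassociative singularity need not be Seifert fibered, or even prime. Up to finitely many cases, this determines the links that are not Seifert fibered among the cones with a continuous symmetry. The cones are found by reducing the coassociative equations to a Monge--Amp\`ere system and gluing many complex quadric cones to three or four Lawson--Osserman cones.
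\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Coassociative geometry has had singular examples since it began in 1982, when Harvey and Lawson \cite{hl} showed that the Lawson--Osserman cone \cite{lo} is calibrated. Cones are the local models for singular coassociative $4$-folds in $G_2$-manifolds, and in particular for the singular fibers of coassociative fibrations \cite{lotaystab}. The cones with homogeneous links were found by Mashimo \cite{mashimo}. Much larger families came from the work of Lotay \cite{lotay2r} and Fox \cite{fox} on cones ruled by $2$-planes, and from Fox's surface bundles over null-torsion holomorphic curves. Lotay \cite{lotayruled} later described the links that are ruled by circles of constant radius, and observed that every example known at the time is of this kind.

These constructions leave open a basic question: what can the link of an isolated coassociative singularity be? A closed oriented $3$-manifold foliated by circles is Seifert fibered \cite{epstein}, so no ruling can produce anything else. Complex surfaces in $\C^3$ are coassociative, and the link of a normal complex surface singularity is always irreducible \cite{neumann}. For special Lagrangian cones in $\C^3$, the step beyond the links reached by explicit methods was taken by Haskins and Kapouleas \cite{hk}, and embedded links of higher genus were recently found by Heller, Ouyang and Pedit \cite{hop}.

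This article takes that step for coassociative cones. Theorem \ref{thm:main} states that \emph{for every sufficiently large $n$ there is a coassociative cone with an isolated singularity whose link is diffeomorphic to $\#_n(S^1\times S^2)$.} To our knowledge these are the first isolated conical coassociative singularities whose links are not Seifert fibered. They admit no ruling by circles of any shape, and their fundamental groups are free. Corollary \ref{cor:sym} shows that a cone with a continuous symmetry can have no other kind of non-Seifert link.

The cones are invariant under a circle that fixes an associative $3$-plane. The quotient of such a link is a Legendrian surface in a $5$-sphere that solves a Monge--Amp\`ere equation. If this surface has a boundary, which comes from the fixed points, then the link is $\#_n(S^1\times S^2)$, where $n$ is the first Betti number of the surface. The surface will be built from two spheres and one or two discs, all quotients of Lawson--Osserman cones, and $k$ quotients of a complex quadric cone. The pieces are joined by necks that are exponentially small in $k$.

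Two ideas are borrowed. The reduction by a circle follows the pattern of Joyce's work on special Lagrangian $3$-folds \cite{joyce} and that of Esfahani and Li \cite{el}. The use of many necks to make each neck exponentially small is due to Kapouleas and Yang \cite{ky}, and the way the necks are matched to Green's functions is adapted from the linearized doubling of minimal surfaces by Kapouleas and McGrath \cite{kap,km}. None of their theorems is used in the proof.

The article is arranged as follows. Section \ref{sec:coass} fixes conventions, and Section \ref{sec:circle} carries out the reduction. Section \ref{sec:pieces} describes the three kinds of pieces and their Jacobi operators. Section \ref{sec:green} studies the Green's function that determines where the necks go. Section \ref{sec:config} places the pieces, and Section \ref{sec:glue} glues them. Section \ref{sec:embed} shows that the result can be chosen to be embedded and identifies its topology.

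\section{Coassociative Cones in $\R^7$}\label{sec:coass}

Give $\R^7=\R\oplus\C^3$ the coordinates $(x_3,z_1,z_2,z_3)$, with $z_1=x_1+ix_2$, and let
\[
\varphi=\ed x_3\w\frac i2\sum_j\ed z_j\w\ed\bar z_j-\Im(\ed z_1\w\ed z_2\w\ed z_3).
\]
The stabilizer of $\varphi$ is $G_2$. It contains ${\rm SU}(3)$, and hence the diagonal torus $T^2$ and the cyclic permutations of the $z_j$. A $4$-fold is \emph{coassociative} if $\varphi$ vanishes on it. It is then oriented and calibrated by $*\varphi$, so it is volume minimizing \cite{hl}. The cone over a $3$-fold $L\subset S^6$ is coassociative exactly when $L$ is Lagrangian for the nearly K\"ahler structure \cite{lotayruled}.

\begin{defn}
A coassociative cone has an \emph{isolated singularity} if it is the cone over a closed, smooth, embedded $3$-fold $L\subset S^6$. This $3$-fold is its \emph{link}.
\end{defn}

\section{Cones with a Circle Symmetry}\label{sec:circle}

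Let $S^1$ act by $(x_3,z_1,e^{is}z_2,e^{-is}z_3)$. The orbit space is $\R^3\times\R^3$, with coordinates $x$ and $y$, where
\[
y_1+iy_2=\overline{z_2z_3},\qquad y_3=\tfrac12(|z_2|^2-|z_3|^2).
\]
The action is free where $y\neq0$ and trivial where $y=0$. Put $V=1/(2|y|)$ and
\[
\sigma=\sum_i\ed x_i\w\ed y_i,\qquad
\psi+iV^{1/2}\Upsilon=\bigwedge_{j=1}^3(\ed x_j+iV^{1/2}\ed y_j),
\]
with $\psi$ and $\Upsilon$ real. Explicitly, with sums over cyclic permutations,
\[
\psi=\ed x_{123}-V\sum\ed x_1\w\ed y_2\w\ed y_3,\qquad
\Upsilon=\sum\ed y_1\w\ed x_2\w\ed x_3-V\ed y_{123}.
\]
The Gibbons--Hawking description of $\C^2$ gives $\varphi=\psi+\varpi\w\sigma$, where $\varpi$ is the connection form (see \cite[\S2]{el}). So an invariant $4$-fold is coassociative if and only if $\sigma$ and $\psi$ vanish on its quotient.

Dilation is generated by $E=\sum(x_i\partial_{x_i}+2y_i\partial_{y_i})$. The diagonal action of ${\rm O}(3)$ and the involution $\iota(x,y)=(x,-y)$ preserve $\sigma$ and $\psi$ up to sign. Identify $S^6/S^1$ with a smooth hypersurface $Y\subset\R^6$ that is transverse to $E$, is invariant under these symmetries, and agrees with $\{|x|=1\}$ where $|y|\le3|x|^2$. Let $Y_0=Y\cap\{y\ne0\}$ and
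\[
\theta=\tfrac13E\lhk\sigma,\qquad \Psi=E\lhk\psi.
\]
Then $\theta$ is a contact form on $Y$ and $\ed\theta=\sigma$.

\begin{defn}
An \emph{integral surface} is a Legendrian surface on which $\Psi$ vanishes.
\end{defn}

Thus a surface in $Y_0$ is integral if and only if its preimage in $S^6$ is Lagrangian.

On $\{|x|=1\}$ write $y=3wx+p$ with $p\perp x$. Then $\theta=\ed w-p\cdot\ed x$, so this is the jet space $J^1S^2$. The \emph{graph} $p=\nabla w$ of a function on $S^2$ corresponds to the $3$-fold $y=\nabla u$, where $u=|x|^3w(x/|x|)$. There $\psi=(1-V\sigma_2(D^2u))\,\ed x_{123}$, where $\sigma_2$ is the second elementary symmetric function. The radial, mixed and tangential blocks of $D^2u$ are $6w$, $2\nabla w$ and $\nabla^2w+3w$. Hence
\[
\sigma_2(D^2u)=\det(\nabla^2w+9w)-4|y|^2,\qquad |y|^2=9w^2+|\nabla w|^2,
\]
and the graph is integral if and only if
\begin{equation}\label{eq:ma}
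\det(\nabla^2w+9w)=4|y|^2+2|y|.
\end{equation}
The tangent planes of graphs are dense among Legendrian planes. So on every Legendrian surface in $J^1S^2$,
\begin{equation}\label{eq:Psi}
\Psi=(1+2|y|)\,\omega_1\w\omega_2-\frac{\pi_1\w\pi_2}{2|y|},\qquad \pi_i=Dp_i+9w\,\omega_i,
\end{equation}
where $\omega_i$ is an oriented orthonormal coframe of $S^2$ and $D$ is the covariant differential.

Up to a tangential field, a Legendrian variation $Z$ of an integral surface is determined by the function $f=\theta(Z)$, which is arbitrary. The first variation of $\Psi$ is a $2$-form $\mcl f$, and $\mcl$ will be called the \emph{Jacobi operator}. Put $R^2=|x|^2+2|y|$. For a vector field $K\in\mathfrak{so}(3)$ of the diagonal action put
\[
\beta_K=R^{-4}E\lhk(K\lhk\Upsilon).
\]

\begin{lem}\label{lem:noether}
On a closed oriented integral surface in $Y_0$, the form $\int R^{-6}f_1\,\mcl f_2$ is symmetric. On any Legendrian surface in $Y_0$,
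\begin{equation}\label{eq:noether}
\ed\beta_K=12R^{-6}\theta(K)\,\Psi.
\end{equation}
\end{lem}
\begin{proof}
The forms $R^{-3}\theta$, $R^{-3}\Psi$ and $\beta_K$ descend to the space of orbits of $E$, so we may compute on $\{R=1\}$. This hypersurface has unit normal $E$ in the Hermitian metric $|\ed x|^2+V|\ed y|^2$, whose fundamental form is $V^{1/2}\sigma$. Let $\Omega=\psi+iV^{1/2}\Upsilon$. If $v_1,v_2$ is an orthonormal basis of a Legendrian plane, then $E,v_1,v_2$ is a unitary basis. So for $Z\perp E$,
\[
\Omega(Z,v_1,v_2)=iV^{1/2}\sigma(E,Z)\,\Omega(E,v_1,v_2).
\]
The imaginary part says that $Z\lhk\Upsilon=3\theta(Z)\Psi$ on the plane.

The form $\Upsilon$ is closed. Integrating it over the members of a two-parameter Legendrian family therefore gives a closed $1$-form on the parameter space, with components $3\int\theta(Z_i)\Psi$. At an integral surface, closedness is the symmetry claimed. Since $\Upsilon$ is also rotation invariant and homogeneous of degree $4$, Cartan's formula gives $\ed\beta_K=4K\lhk\Upsilon$ on $\{R=1\}$. This proves \eqref{eq:noether}.
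\end{proof}

\section{Three Integral Surfaces}\label{sec:pieces}

Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. The \emph{height} of $x\in S^2$ is $t=x\cdot e_3$.

\subsection{The Spheres}
The constants $w=\pm\frac2{15}$ solve \eqref{eq:ma}. Call their graphs $S_\pm$. The cone corresponding to $S_+$ is the Lawson--Osserman cone. Linearizing \eqref{eq:Psi} gives
\begin{equation}\label{eq:LS}
\mcl f=\mp\tfrac32(\Delta+5)f\;\omega_1\w\omega_2\qquad\text{on }S_\pm.
\end{equation}
This operator is invertible, because $5$ is not of the form $j(j+1)$. (All the infinitesimal deformations of this cone were computed in \cite{lotaystab}.)

\subsection{The Conic}
Let $c=\frac25$ and let $Q\subset Y_0$ be the quotient of the complex cone $x_3=0$, $z_2z_3=cz_1^2$. It is an embedded integral $2$-sphere, which will be called a \emph{conic}. It has two points with $x=0$, where $y$ is parallel to $\pm e_3$. The rest of it lies over a great circle and is given in $J^1S^2$ by
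\begin{equation}\label{eq:Q}
x=(\cos\phi,\sin\phi,0),\quad w=w_Q(\phi)=\tfrac2{15}\cos3\phi,\quad p=w_Q'(\phi)\,\partial_\phi+y_3e_3 .
\end{equation}
So $Q$ meets $S_+\cup S_-$ in six points, spaced $\pi/3$ apart and lying alternately on $S_+$ and $S_-$. At each of them the projection of $Q$ to $T^*S^2$ is transverse to the zero section. A point where a surface meets $S_\pm$ in this way will be called a \emph{node}.

\begin{lem}\label{lem:Q}
The Jacobi operator of $Q$ is elliptic. Its kernel has the basis $Z_0=\Re z_1^3$ and $Z_j=\theta(K_j)$, where $K_1,K_2,K_3$ is a basis of $\mathfrak{so}(3)$. At the nodes on $S_\pm$ one has $Z_0=\pm1$ and $Z_1=Z_2=Z_3=0$.
\end{lem}
\begin{proof}
Write $z=z_1=re^{i\phi}$. The Legendrian surfaces near $Q$ correspond to functions $U(z,y_3)$ that are homogeneous of degree $3$ under $E$, through
\[
y_1=U_{x_1},\qquad y_2=U_{x_2},\qquad x_3=-U_{y_3}.
\]
The variation $f$ of $U$ equals $\theta$ of the variation field. The equation $\psi=0$ reads $\Delta_zU+2|y|U_{y_3y_3}=\det D^2U$, and $Q$ is given by $U=\frac c3\Re z^3$. So the Jacobi equation is
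\[
\Delta_zf+\Big(2\sqrt{y_3^2+c^2r^4}+4c^2r^2\Big)f_{y_3y_3}=0,
\]
which is elliptic.

Put $s=y_3/r^2$, $q=\sqrt{s^2+c^2}$ and $M=1+2q$. A Fourier component $r^3g(s)e^{im\phi}$ of a solution satisfies the first of the following equations, and differentiation gives the second:
\begin{equation}\label{eq:Qode}
2qMg''-8sg'+(9-m^2)g=0,\qquad
\Big(\frac qMg''\Big)'+\frac{1-m^2}{2M^2}\,g'=0.
\end{equation}
Smoothness of $f_{y_3}=rg'(s)e^{im\phi}$ at $z=0$ implies that $|g'|$ is at most a constant times $|s|^{(1-|m|)/2}$ for large $|s|$. If $|m|\ge2$, the maximum principle gives $g'=0$, so $g=0$ unless $|m|=3$. If $|m|=1$, then $g'$ is bounded and $qg''/M$ is constant. So $g''=0$, and $g$ is a multiple of $s$.

If $m=0$, substitute $s=c\sinh\tau$ and $g'=M^{1/2}\gamma$. Then $\gamma(\tau)$ is bounded and $\ddot\gamma+W\gamma=0$, where, with $a=2c=\frac45$,
\[
0<W=\frac34\,\frac{a(a+\cosh\tau)}{(1+a\cosh\tau)^2}\le\frac{15}{16}\cdot\frac1{1+\cosh\tau}.
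\]
Thus $\dot\gamma\to0$ at both ends and $\int W\gamma=0$. In the Mercator coordinate $\tau/2$, the Poincar\'e inequality of the round sphere says that $\int(\gamma-\gamma_0)^2/(1+\cosh\tau)\le\int\dot\gamma^2$ for some constant $\gamma_0$. Hence
\[
\int\dot\gamma^2=\int W\gamma^2\le\int W(\gamma-\gamma_0)^2\le\frac{15}{16}\int\dot\gamma^2.
\]
So $\gamma=0$, and then $g=0$.

The kernel is therefore spanned by $\Re z^3$, $\Im z^3$, $x_1y_3$ and $x_2y_3$. The last three span the components of $x\times y$, which are the functions $\theta(K)$ up to sign.
\end{proof}

\subsection{The Cap}
The Lawson--Osserman cone is swept out, under $T^2$ and dilations, by the curve
\[
(x_3,z_1,z_2,z_3)=\big(\tfrac{\sqrt5}2\cos2s,\ \tfrac{\sqrt5}2\sin2s,\ \cos s,\ \sin s\big),\qquad 0\le s\le\tfrac\pi2.
\]
Apply $(z_1,z_2,z_3)\mapsto(z_2,z_3,z_1)$ and pass to the quotient. Then apply $\iota$ and the reflection in $e_3^\perp$. The result is an integral disc $C$, invariant under rotation about $e_3$. With $u=\cos^2s$ and $e$ a unit vector orthogonal to $e_3$, it is represented by
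\[
x=\sqrt u\,e+\tfrac{\sqrt5}2(1-2u)e_3,\qquad y=(1-u)\big(-\sqrt{5u}\,e+\tfrac12(1-5u)e_3\big).
\]
Its boundary $u=1$ lies in $\{y=0\}$, and $|y|\le2|x|^2$ throughout. Putting $D=5-16u+20u^2$ and rescaling to $|x|=1$ gives
\[
t=\frac{\sqrt5\,(1-2u)}{D^{1/2}},\qquad w=\frac{2\sqrt5\,(1-u)^2(1-10u)}{3D^{3/2}}.
\]
Here $\ed t/\ed u<0$, and $\ed w/\ed u$ has the sign of $(1-u)(5u-2)$. So $C$ is the graph of a function $w_C$ on $\{t\ge-\sqrt5/3\}$. The values $u=\frac15,\frac23,\frac45$ give $t=3/\sqrt{13},\,-\sqrt{5/29},\,-\frac35$ and $3w=-0.68\ldots,\,-0.48\ldots,\,-0.112$. It follows that
\begin{equation}\label{eq:wC}
\begin{aligned}
w_C&<0&&\text{for }-\sqrt5/3<t\le0.83,\\
w_C&<-\tfrac2{15}&&\text{for }-0.41\le t\le0.83,\\
w_C&>-\tfrac2{15}&&\text{for }t\le-0.6.
\end{aligned}
\end{equation}
At the north pole $w_C=\frac2{15}$ and $\nabla^2w_C=-18w_C$. So $C$ meets $S_+$ in a node there. The determinant in \eqref{eq:ma} never vanishes in the interior of $C$, so
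\begin{equation}\label{eq:concave}
\nabla^2w_C+9w_C<0
\end{equation}
in the whole interior.

Let $C'$ be the mirror image of $C$ in $e_3^\perp$. The surfaces $C$, $C'$ and $\iota C$ will be called \emph{caps}. Their nodes are at the north pole of $S_+$, the south pole of $S_+$ and the north pole of $S_-$, respectively.

\begin{lem}\label{lem:caps}
The surfaces $S_+,S_-,C,C',\iota C$ are pairwise disjoint, apart from these three nodes and the common boundary of $C$ and $\iota C$.
\end{lem}
\begin{proof}
Each is the graph of a function of $t$. Away from the poles and from $y=0$, equation \eqref{eq:ma} is a regular second order ODE for such a function. So two of the surfaces that meet there agree on their common domain. This is false for $C$ and $\iota C$, and for the two spheres. For every other pair it is false because $y$ vanishes on the boundary of a cap and does not vanish on the other surface at that height. The poles and the boundaries are checked directly.
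\end{proof}

\subsection{The Boundary of a Cap}\label{sec:boundary}
Near the circle $t=-\sqrt5/3$ write the metric of $S^2$ as $\ed b^2+a(b)^2\ed\phi^2$, with $b=0$ on the circle, and write $p=B\,\ed b+p_2\,a\,\ed\phi$. Choose the sign of $b$ so that $B\ge0$ on $C$. Then $B$ has a simple zero on $\partial C$, so $(B,\phi)$ are coordinates there. A function $g(B,\phi)$ on $B\ge0$ defines a Legendrian surface with boundary in $\{y=0\}$ by
\begin{equation}\label{eq:bdry}
b=-(Bg)_B,\qquad p_2=Bg_\phi/a,\qquad w=-B^2g_B.
\end{equation}
This is the partial Legendre transform $w-Bb=Bg$. The cap is given by a smooth function $g_0(B)$. Regard $g$ as a function on $\R^4\times S^1$ that is radial in $q\in\R^4$, with $B=|q|^2/2$.

\begin{lem}\label{lem:bdry}
For $g$ near $g_0$ and $B$ small, $\Psi=\mathcal F\,\ed B\w\ed\phi$, where $\mathcal F$ is a smooth elliptic function of the $2$-jet of $g$ on $\R^4\times S^1$. If $g$ is smooth, the preimage of \eqref{eq:bdry} in $S^6$ is a smooth $3$-fold with no boundary along $B=0$.
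\end{lem}
\begin{proof}
In \eqref{eq:Psi} one has $|y|=B\big(1+g_\phi^2/a^2+9(Bg_B)^2\big)^{1/2}$ and
\[
\pi_1=\ed B-p_2a'\ed\phi+9w\,\ed b,\qquad \pi_2=\ed p_2+(Ba'+9wa)\,\ed\phi.
\]
The coefficients of $\ed\phi$ in $\pi_1$ and $\pi_2$ are both divisible by $B$. So $\mathcal F$ is a smooth function of
\[
B,\quad g,\quad g_\phi,\quad g_{\phi\phi},\quad Bg_B=\tfrac12q\cdot\nabla g,\quad Bg_{B\phi}=\tfrac12q\cdot\nabla g_\phi,\quad (Bg)_{BB}=\tfrac12\Delta_{\R^4}g .
\]
At $g=g_0$ and $q=0$ its linearization has principal part $-\frac a2\Delta_{\R^4}-\frac1{2a}\partial_\phi^2$.

If $g$ is smooth on $\R^4\times S^1$, it is smooth in $(B,\phi)$. Then $y/B$ is smooth and nonzero, so locally it lifts to a smooth map $(q_2,q_3)$ into $\C^2\setminus0$. Up to radial projection, the preimage is parametrized by the immersion $(\zeta,\phi)\mapsto(x,\zeta q_2,\bar\zeta q_3)$, where $\zeta\in\C$ and $B=|\zeta|^2$.
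\end{proof}

A variation $\dot g$ corresponds to $f=B\dot g$. Near the boundary of a cap, functions $f$ will always be measured by the $C^{2,1/2}$ norm of $f/B$ on $\R^4\times S^1$. A $2$-form will be measured by the $C^{0,1/2}$ norm there of its coefficient of $\ed B\w\ed\phi$. Let $\Z_k$ act by rotations about $e_3$.

\begin{lem}\label{lem:capinv}
For large $k$ the Jacobi operator of a cap is invertible on the $\Z_k$-invariant parts of these spaces, with inverse bounded independently of $k$.
\end{lem}
\begin{proof}
Extend $B$ to a rotation invariant function that is positive inside $C$. Collapse the $3$-spheres over $\partial C$ in $C\times S^3$ to get a closed $5$-manifold. By Lemma \ref{lem:bdry}, the operator $\dot g\mapsto\mcl(B\dot g)$ is the restriction to ${\rm SO}(4)$-invariant functions of an invariant scalar elliptic operator on this manifold. It is therefore Fredholm of index zero, and so is its $\Z_k$-invariant part.

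Suppose an element of the kernel is invariant under all rotations about $e_3$. By Lemma \ref{lem:bdry} it gives a smooth $T^2$-invariant infinitesimal Lagrangian deformation of the preimage of $C$. Undoing the symmetries that defined $C$ turns this into such a deformation of the Lawson--Osserman link, and so into an element of the kernel of \eqref{eq:LS}. Hence it vanishes.

So the kernel involves only finitely many Fourier modes, none of them zero. For large $k$ all $\Z_k$-invariant functions are $L^2$-orthogonal to it, and the lemma follows.
\end{proof}

\section{The Green's Function of $\Delta+5$}\label{sec:green}

Let $\nu=(\sqrt{21}-1)/2$, so that $\nu(\nu+1)=5$ and $\sin\pi\nu<-0.6$. Let $P$ be the Legendre function of degree $\nu$:
\[
(1-t^2)P''-2tP'+5P=0,\qquad P(1)=1.
\]
It is classical \cite[Ch.~14]{dlmf} that $P(-t)=A_1(t)\log(1-t)+A_2(t)$, where $A_1$ and $A_2$ are analytic on $(-1,1]$ and $A_1(1)=\frac1\pi\sin\pi\nu$. Consequently
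\begin{equation}\label{eq:wronskian}
(1-t^2)\big(P'(t)P(-t)+P(t)P'(-t)\big)=\tfrac2\pi\sin\pi\nu,
\end{equation}
and the Green's function of $\Delta+5$ with singularity $\log|x-x'|$ is
\[
\Gamma(x,x')=c_\nu P(-x\cdot x'),\qquad c_\nu=\frac{\pi}{2\sin\pi\nu}<0.
\]

Let $T$ be the rotation by $2\pi/k$ about $e_3$. If $x$ and $x'$ have heights $t>t'$, then
\begin{equation}\label{eq:mean}
\frac1k\sum_{j=0}^{k-1}\Gamma(T^jx,x')\longrightarrow c_\nu P(t)P(-t')\qquad\text{as }k\to\infty.
\end{equation}
Indeed, the limit is the mean over a circle. As a function of $t$ it solves Legendre's equation, and it is regular at $t=1$ with value $c_\nu P(-t')$. In the same way,
\[
G_k(t):=\frac1k\sum_{j=1}^{k-1}\Gamma(T^jx,x)\longrightarrow G(t):=c_\nu P(t)P(-t).
\]
This convergence holds in $C^2$ on compact subsets of $(0,1)$. The reason is that for a rotation by $\phi$ the singular factor is $\log(1-t^2)+\log(1-\cos\phi)$, so the $t$-derivatives of the summand are continuous in $\phi$.

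With $x$ of height $t$, define
\[
\delta_N=-\frac{2\,\Gamma(x,e_3)\,\partial_t\Gamma(x,e_3)}{G(t)G''(t)},\qquad
\delta_S=-\frac{2\,\Gamma(x,-e_3)\,\partial_t\Gamma(x,-e_3)}{G(t)G''(t)}.
\]
These numbers will measure how far a cap at either pole displaces a ring of necks.

\begin{lem}\label{lem:green}
One has $P(0)\ne0$, and $G$ has a nondegenerate critical point $t_*\in(0.6,0.7)$ with $G(t_*)>0$. Let $\vartheta_*\in(0,\frac\pi2)$ satisfy $\sin\vartheta_*=2t_*/\sqrt3$. Then, at $t=t_*$,
\[
0<\delta_*:=\frac{|\delta_N-\delta_S|\tan\vartheta_*}{\pi(3+\cos^2\vartheta_*)}<1.
\]
\end{lem}
\begin{proof}
Legendre's equation has the even and odd solutions
\[
P_e=1-\tfrac52t^2-\tfrac5{24}t^4-\cdots,\qquad P_o=t-\tfrac12t^3-\tfrac7{40}t^5-\tfrac5{48}t^7-\cdots.
\]
Their coefficients obey $(j+1)(j+2)c_{j+2}=(j(j+1)-5)c_j$. So in each series the coefficients with $j\geq2$ are negative and $j|c_j|$ decreases. Comparison with geometric series gives
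\[
P_e(0.6)>0>P_e(0.7),\qquad P_o'(0.6)>0>P_o'(0.7),
\]
and shows that $P_o>0$, $P_e'<-3$ and $|P_o'|<0.46$ on $[0.6,0.7]$.

Next, $P=\sum a_j(\frac{1-t}2)^j$ with $(j+1)^2a_{j+1}=(j(j+1)-5)a_j$. Thus $a_0,a_1,a_2$ are $1,-5,\frac{15}4$, and $0<ja_j\le\frac54$ for $j\ge3$. This gives $P(0)\le-\frac{11}{24}$ and $0<P'(0)\le\frac58$. So $P=P(0)(P_e-\lambda P_o)$ with $0<\lambda<1.4$, and $G$ is a positive multiple of $\lambda^2P_o^2-P_e^2$. It follows that $G'(0.6)>0>G'(0.7)$, and that $G>0$ at the zero of $P_e$. Let $t_*$ be a point where $G$ attains its maximum on $[0.6,0.7]$.

Write $P_\pm=P(\pm t_*)$ and $\alpha=P'(t_*)/P_+$. Since $G'(t_*)=0$, equation \eqref{eq:wronskian} and Legendre's equation give
\[
|\alpha P_+P_-|=\frac{|\sin\pi\nu|}{\pi(1-t_*^2)},\qquad G''(t_*)=-2N\,G(t_*),\qquad N:=\alpha^2+\frac5{1-t_*^2}.
\]
So $t_*$ is nondegenerate, $\delta_N=-\alpha/(NP_+^2)$ and $\delta_S=\alpha/(NP_-^2)$. Hence
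\[
0<|\delta_N-\delta_S|<\frac{\pi(1-t_*^2)}{|\sin\pi\nu|}\left(\Big|\frac{P_+}{P_-}\Big|+\Big|\frac{P_-}{P_+}\Big|\right).
\]
The last factor is $2(1+s^2)/(1-s^2)$, where $s=|P_e|/(\lambda P_o)=\lambda|P_o'/P_e'|<0.215$ at $t_*$. So it is less than $2.2$. Finally, $\tan\vartheta_*<1.38$ and $(1-t_*^2)/(3+\cos^2\vartheta_*)<\frac2{11}$. Therefore $\delta_*<2.2\cdot1.38\cdot\frac2{11}/0.6=0.92$.
\end{proof}

\section{A Ring of Conics}\label{sec:config}

For $t_+$ and $t_-$ near $t_*$ choose, smoothly in $t_\pm$, unit vectors $x_\pm$ of heights $t_\pm$ with $x_+\cdot x_-=\frac12$. Let $Q_0$ be the rotated copy of $Q$ that has a node on $S_+$ over $x_+$ and a node on $S_-$ over $x_-$. Put $Q_j=T^jQ_0$.

The nodes of $Q_0$ lie over $\pm x_+$, $\pm x_-$ and $\pm(x_+-x_-)$. When $t_\pm=t_*$, the three nodes on either sphere have heights $t_*$, $0$ and $-t_*$. The great circle under $Q_0$ is inclined to the equator at an angle $\vartheta\in(0,\frac\pi2)$, where
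\begin{equation}\label{eq:incline}
\sin^2\vartheta=\tfrac13(t_++t_-)^2+(t_+-t_-)^2.
\end{equation}

\begin{lem}\label{lem:QC}
For $t_\pm$ near $t_*$, the distance from $Q_0$ to each cap has a positive lower bound.
\end{lem}
\begin{proof}
By compactness it suffices to prove disjointness when $t_\pm=t_*$. The heights of the nodes are the same after applying $\iota$ or the reflection, so it suffices to treat $C$.

Extend $w_C$ by zero to a $C^{1,1}$ function on $S^2$, and let $d=w_C-w_Q$ along the great circle under $Q_0$. Then $d''+9d\le0$, by \eqref{eq:Q} and \eqref{eq:concave}. A common point of $Q_0$ and $C$ has $y\neq0$ and lies over a point $\phi_1$ where $d=d'=0$. Hence $d\le0$ within distance $\pi/3$ of $\phi_1$.

The heights on the great circle are at most $\sin\vartheta_*<0.81$. Since $w_Q\ge-\frac2{15}$, the first two lines of \eqref{eq:wC} show that $w_Q(\phi_1)<0$ and that $\phi_1$ has height less than $-0.41$. So $\phi_1$ is within $\pi/6$ of a node on $S_-$, and $w_C\le-\frac2{15}$ at that node. The third line of \eqref{eq:wC} excludes the node of height $-t_*$. Within $\pi/6$ of the other two nodes, the height is at least $-\frac12\sin\vartheta_*>-0.41$. This is a contradiction.
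\end{proof}

The conics miss one another provided that an arithmetic condition holds.

\begin{lem}\label{lem:QQ}
Let $\omega(\vartheta)=\frac1\pi\arctan(\sqrt3/\cos\vartheta)$ and fix $\delta>0$. There is an $N$ with the following property. If $k$ is large, $t_\pm$ are near $t_*$, and
\begin{equation}\label{eq:arith}
\operatorname{dist}(k\,\omega(\vartheta),\Z)\ge\delta,
\end{equation}
then the distance between any two of the $Q_j$ is at least $k^{-N}$.
\end{lem}
\begin{proof}
Measure $\phi$ from the highest point of the great circle. Then $w_Q=\frac2{15}\cos3(\phi-\phi_0)$ with $\phi_0$ near $\pm\pi/6$. Rotate $Q_0$ about $e_3$ by an angle $2s\in(0,2\pi)$. The points with $x=0$ on the two conics are distinct. A crossing of the two great circles has coordinate $\phi$ on one and $-\phi$ on the other, where $\tan\phi=\pm\cos\vartheta\tan s$. The two values of $w$ there differ by $\frac4{15}\sin3\phi\sin3\phi_0$. So the conics can meet only if $\sin3\phi=0$, that is, only if
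\[
e:=\sin s\,(\cos^2\vartheta\sin^2s-3\cos^2s)=0.
\]
Measure distance in the model $\{|x|^4+|y|^2=1\}$ of $Y$. Then $e$ and the distance between the conics are continuous semialgebraic functions of $(t_\pm,\cos s,\sin s)$ on a compact set, and $e$ vanishes wherever the distance does. By the \L ojasiewicz inequality \cite[\S2.6]{bcr}, the distance is at least a constant times a power of $|e|$. For $s=\pi j/k$ with $0<j<k$, condition \eqref{eq:arith} bounds $|e|$ below by a constant times $1/k$.
\end{proof}

\section{A Gluing Construction}\label{sec:glue}

Fix one of the four sets of caps
\begin{equation}\label{eq:sets}
\{C\},\qquad\{C'\},\qquad\{C,C'\},\qquad\{C,\iota C\}.
\end{equation}
The \emph{pieces} are these caps, the spheres $S_\pm$ and the conics $Q_0,\dots,Q_{k-1}$. The \emph{open nodes} are the nodes of the caps and the $2k$ nodes over $T^jx_\pm$. Each open node will be replaced by a neck. All other intersections are ignored until Section \ref{sec:embed}. Everything in this section is $\Z_k$-invariant. The index $e$ runs over the orbits of open nodes: $e=\pm$ stands for the orbit of $x_\pm$, and $e=i$ for the node of a cap, which lies over a pole $x_i$.

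\subsection{Charts and Nodes}
A \emph{chart} along a Legendrian surface $\Sigma$ is a local diffeomorphism to $Y$ from a neighborhood of the zero section of $J^1\Sigma$ that extends $\Sigma$ and pulls $\theta$ back to the canonical contact form. Charts exist by the Legendrian neighborhood theorem \cite{geiges}. A chart assigns to each small function $f$ a Legendrian surface, its \emph{graph}. Translation by $f$ gives a chart along that graph.

Two charts can be patched over an annulus with flat coordinates $\xi$. Their transition map covers a symplectic map of the cotangent bundle that fixes the zero section. This map has a generating function $\xi\cdot p+W(\xi,p)$, where $W$ vanishes to second order at $p=0$. Multiply $W$ by a cutoff function of $\xi$. The bounds for the patched chart depend polynomially on those for the transition map and its inverse.

On $S_\pm$ use the chart $w=\pm\frac2{15}+f$. On the conics use rotated copies of one fixed chart. On $C$ patch the chart $w=w_C+f$ to the chart \eqref{eq:bdry}, in which $f=B(g-g_0)$, and carry this to the other caps by symmetry.

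Suppose that a piece $A$ meets $S_\pm$ in a node. Take normal coordinates $\hat x$ on $S^2$ there, with dual coordinates $p$. By transversality, $A$ projects to $\hat x=\nabla W(p)$ for some $W$ that vanishes to second order at $0$. Define the \emph{node coordinates}
\[
z=\hat x-\nabla W(p),\qquad v=p,\qquad h=w\mp\tfrac2{15}-p\cdot\nabla W+W,
\]
and regard $z$ and $v$ as complex numbers when convenient. Then
\[
\theta=\ed h-v\cdot\ed z,\qquad S_\pm=\{v=h=0\},\qquad A=\{z=h=0\}.
\]
These coordinates provide charts along both pieces. Their graphs are
\begin{equation}\label{eq:nodegraphs}
h=f(z),\ \ v=\nabla f\qquad\text{and}\qquad h-v\cdot z=f(v),\ \ z=-\nabla f.
\end{equation}
Modulo $\theta$ and $\ed\theta$,
\begin{equation}\label{eq:nodePsi}
\Psi=\kappa\,(\ed v_1\w\ed z_2-\ed v_2\w\ed z_1)+\Psi',\qquad\kappa=\mp\tfrac32,
\end{equation}
where $\Psi'$ involves only $\ed z$ and $\ed v$, vanishes at the node, and pulls back to zero on both pieces. (Here $z_1,z_2$ are the real components of $z$.) Indeed, $\Psi$ vanishes on both pieces, and its mixed terms at the node are determined modulo $\ed\theta$ by the symbol of \eqref{eq:LS}. In particular the principal part of the Jacobi operator of $A$ at the node is $-\kappa\,\Delta_v\,\ed v_1\w\ed v_2$.

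The model neck is $h=\eps\log|z|+a$, on which $v=\eps/\bar z$. As a graph over $A$ it is
\begin{equation}\label{eq:model}
h-v\cdot z=-\eps\log|v|+a+\eps(\log|\eps|-1).
\end{equation}

\subsection{The Approximate Solution}
The parameters are $X=(\ell,\Lambda,\tau_-,(\tau_i),t_+,t_-)$. Put
\[
\eps=e^{-k\ell},\qquad\tau_+=1,\qquad\eps_e=\tau_e\eps,\qquad\rho=\eps^{1/3}.
\]
The point $X$ ranges over a small closed ball, independent of $k$, about the point $X_*$ given by
\[
\ell=G(t_*),\quad\Lambda=0,\quad\tau_-=1,\quad\tau_i=\Gamma(x_i,x_\pm)/G(t_*),\quad t_\pm=t_*.
\]
By Lemma \ref{lem:green}, $\ell>0$ and every $\tau_e$ is nonzero on this ball.

Choose $2$-forms $\eta_0,\dots,\eta_3$ on $Q$, supported away from the nodes, such that $\int R^{-6}Z_j\eta_{j'}=\delta_{jj'}$. By Lemmas \ref{lem:noether} and \ref{lem:Q} there are functions $H_\pm$ on $Q_0$ with the singularity $-\log|v|$ at the node over $x_\pm$ that satisfy
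\[
\mcl H_\pm=\pm c_1\eta_0
\]
elsewhere. The constant $c_1\neq0$ is the same for both signs. This is because $|\kappa|$ and $R$ agree at the two nodes, and the symbol of $\mcl$ has one sign on the connected surface $Q$. By Lemma \ref{lem:capinv} each cap carries a rotation invariant function $H_i$ with the singularity $-\log|v|$ at its node and with $\mcl H_i=0$ elsewhere. Define $f$ on the pieces by
\begin{equation}\label{eq:f}
\begin{aligned}
f&=\eps_\pm\sum_{j=0}^{k-1}\Gamma(\cdot,T^jx_\pm)+\sum_{i\text{ on }S_\pm}\eps_i\,\Gamma(\cdot,x_i)&&\text{on }S_\pm,\\
f&=\eps_+H_++\eps_-H_-+k\eps\Lambda Z_0&&\text{on }Q_0,\\
f&=\eps_iH_i&&\text{on the caps}.
\end{aligned}
\end{equation}
On the two sides of an open node, $f$ is asymptotic to $\eps_e\log|z|+a_e$ and to $-\eps_e\log|v|+b_e$, for certain constants $a_e$ and $b_e$. Let $f^{\rm reg}_\pm=f-\eps_\pm\Gamma(\cdot,x_\pm)$ on $S_\pm$, and define the \emph{defects}
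\[
d_0=c_1(1-\tau_-),\qquad d_e=\frac{a_e-b_e+\eps_e(\log|\eps_e|-1)}{\eps},\qquad d'_\pm=\frac{\partial_tf^{\rm reg}_\pm(x_\pm)}{\eps}.
\]
By \eqref{eq:model}, $d_e$ measures the failure of a model neck to fit both sides. From \eqref{eq:f},
\begin{equation}\label{eq:dprime}
d'_\pm=\frac k2\tau_\pm G_k'(t_\pm)+\sum_{i\text{ on }S_\pm}\tau_i\,\partial_t\Gamma(x_\pm,x_i).
\end{equation}
As $k\to\infty$, Section \ref{sec:green} gives, uniformly in $X$,
\begin{equation}\label{eq:limits}
\begin{aligned}
d_\pm/k&\to\tau_\pm(G(t_\pm)-\ell)\mp\Lambda,\\
d_i/k&\to\tau_\pm\Gamma(x_i,x_\pm)-\tau_i\ell\qquad(i\text{ on }S_\pm),\\
d'_\pm/k&\to\tfrac12\tau_\pm G'(t_\pm).
\end{aligned}
\end{equation}
These limits and $d_0$ have a common zero at $X_*$. The zero is nondegenerate, since the linearized equations can be solved successively for $\tau_-$, for $t_\pm$, for $(\ell,\Lambda)$ and for the $\tau_i$.

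Let $r$ be a smoothing of the distance to the open nodes on each piece, equal to $|z|$ or $|v|$ near them. Remove small discs about the open nodes and join the pieces by $v=\eps_e/\bar z$ to get an abstract surface $\Sigma$. Its \emph{necks} are the sets $|z|,|v|\le4\rho$, and the \emph{outer part} of a piece is the set $r\ge3\rho$. Give $\Sigma$ a metric of uniformly bounded geometry that equals $|\ed\xi|^2$ on the necks, where $z=e^\xi$, and is comparable to $r^{-2}$ times a fixed metric on each outer part. Let $\|\cdot\|$ be the $C^{2,1/2}$ norm for functions and the $C^{0,1/2}$ norm for $2$-forms, modified near $\partial\Sigma$ as in Section \ref{sec:boundary}.

From here on, $O(a)$ denotes a quantity bounded by $\eps^{-o(1)}a$ as $k\to\infty$, uniformly in $X$. Powers of $k$ and of $\log\eps$ are therefore $O(1)$. For the explicit functions of this subsection, the bound includes any fixed number of derivatives in the metric just chosen.

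Define a Legendrian immersion of $\Sigma$ as follows. On the outer parts take the graph of $f$. Where $\rho\le r\le4\rho$, rewrite this graph in the form \eqref{eq:nodegraphs}. The change of chart alters $f$ by $O(|\nabla f|^2)=O(\eps^2/\rho^2)=O(\eps\rho)$. So the two functions obtained are
\[
\eps_e\log|z|+a_e+O(\eps\rho)\qquad\text{and}\qquad-\eps_e\log|v|+b_e+O(\eps\rho).
\]
Cut off the error terms between $r=3\rho$ and $r=2\rho$. By \eqref{eq:model}, the two sides are then joined exactly by the graph
\begin{equation}\label{eq:neck}
h=\eps_e\log|z|+a_e-\eps\,d_e\,\chi_e,
\end{equation}
where $\chi_e$ is a cutoff function equal to $1$ for $|z|\le\sqrt\eps$ and to $0$ for $|z|\ge2\sqrt\eps$. Put $\eta_e=-\kappa\,\Delta_\xi\chi_e\,\ed\xi_1\w\ed\xi_2$. All the forms $\eta$ are extended $\Z_k$-invariantly.

Along this immersion use the translates of the following charts: those of the pieces on the outer parts, those of \eqref{eq:nodegraphs} where $\rho\le r\le4\rho$, and the first chart of \eqref{eq:nodegraphs} where $|z|,|v|\le2\rho$. Patch them on the overlaps. For a function $F$ on $\Sigma$, let $\mcp(F)$ be the pullback of $\eps^{-1}\Psi$ to the graph of $\eps F$.

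\begin{prop}\label{prop:approx}
The operator $\mcp$ has the following properties.
\begin{enumerate}
\item $\mcp(0)=d_0\eta_0+\sum_ed_e\eta_e+O(\rho)$.
\item On the outer part of a piece and on the necks attached to it, $\mcp'(0)$ differs from the Jacobi operator of that piece by $O(\rho)$.
\item $\|\mcp'(F)-\mcp'(0)\|\le O(1)\|F\|$ when $\|F\|\le\eps^{1/4}$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider first a graph $h=\eps\hat F(\xi)$ over a neck, with $\hat F=O(1)$. On it
\[
v=\eps(\hat F_{\xi_1}+i\hat F_{\xi_2})/\bar z.
\]
Thus $z$ and $\ed z$ are $O(|z|)$, while $v$ and $\ed v$ are $O(\eps/|z|)$ and $h=O(\eps)$. In the form $\Psi'$ of \eqref{eq:nodePsi}, the coefficient of $\ed z_1\w\ed z_2$ is $O(|v|+|h|)$, that of $\ed v_1\w\ed v_2$ is $O(|z|+|h|)$, and the others are $O(|z|+|v|+|h|)$. So
\[
\eps^{-1}\Psi=\big(\kappa\,\Delta_\xi\hat F+O(|z|+\eps/|z|)\big)\,\ed\xi_1\w\ed\xi_2 ,
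\]
and the error is $O(\rho)$. The same holds for graphs over $v$, with the roles of $z$ and $v$ exchanged. For the graph of $\eps\hat F$ over an outer part, Taylor's theorem gives
\[
\eps^{-1}\Psi=\mcl\hat F+O(\eps/r^2)=\mcl\hat F+O(\rho).
\]
Near $\partial\Sigma$ this uses Lemma \ref{lem:bdry}. In each case the error is a smooth function of the $2$-jet of $\hat F$, and its derivatives obey the same bound. On a neck the Jacobi operators of both adjacent pieces equal $\kappa\,\Delta_\xi\,\ed\xi_1\w\ed\xi_2+O(\rho)$, because $z\mapsto\eps_e/\bar z$ is conformal and reverses orientation. This proves (1), and it proves (2) and (3) away from the overlaps.

On an overlap, write the transition maps in terms of $\log z$ or $\log v$ and the $1$-jet of $\hat F$. The transition between the chart of a piece and the corresponding chart \eqref{eq:nodegraphs} is then within $O(\eps/\rho^2)=O(\rho)$ of the identity. The transition between the two charts \eqref{eq:nodegraphs} is the Legendre transformation, with
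\[
\log(v/\eps)=-\bar\xi+\log(\hat F_{\xi_1}+i\hat F_{\xi_2}).
\]
It is used near $\hat F_{\xi_1}+i\hat F_{\xi_2}=\tau_e\ne0$. So all the transitions and their inverses are $O(1)$, before and after patching. This gives (3).

The variation fields that two charts assign to $\eps F$ differ by a tangent field, linear in $\ed F$ with $O(1)$ coefficients. So the two linearizations differ by the Lie derivative of $\mcp(0)$ along that field. On the overlaps $\mcp(0)=O(\rho)$, and (2) follows.
\end{proof}

\subsection{Solving Modulo Finitely Many Obstructions}
Let $j$ run over $0,1,2,3$ and the indices $e$, and put $d_1=d_2=d_3=0$.

\begin{prop}\label{prop:solve}
For large $k$ and every $X$ there are a function $F$ and numbers $\mu_j$ such that
\[
\mcp(F)=\sum_j\mu_j\eta_j,\qquad\|F\|=O(\rho),\qquad\mu_j=d_j+O(\rho).
\]
The $\mu_j$ depend continuously on $X$, and so does $F$ in the $C^2$ topology.
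\end{prop}
\begin{proof}
The main step is to find a right inverse of norm $O(1)$ for the map
\begin{equation}\label{eq:linear}
(F,\mu)\mapsto\mcp'(0)F-\sum\mu_j\eta_j .
\end{equation}
Let $\|\eta\|=1$. Use the functions $\chi_e$ and $1-\chi_e$ to write $\eta$ as a sum of forms $\eta_A$, one for each piece $A$. On $A$, the form $\eta_A$ vanishes where $r\le c\sqrt\eps$, for a fixed $c>0$, and its density is $O(r^{-2})$. Solve $\mcl F_A=\eta_A$, using \eqref{eq:LS} on the spheres and Lemma \ref{lem:capinv} on the caps. On a conic solve it modulo $\eta_0,\dots,\eta_3$, with $F_A$ orthogonal to the kernel.

For each $p>1$ the $L^p$ norm of $\eta_A$ is $O(\eps^{-(p-1)/p})$, and $W^{2,p}\subset C^0$ on a surface. Taking $p$ close to $1$ shows that $\sup|F_A|=O(1)$. (On a cap, first solve a Dirichlet problem on a small fixed disc about the node and cut off. Then apply Lemma \ref{lem:capinv} to the remainder.) The coefficients of $\eta_0,\dots,\eta_3$ are $O(1)$ as well. Schauder estimates on balls of radius $r/2$ bound $F_A$ by $O(1)$ in the norm $\|\cdot\|$. Since $\mcl F_A=0$ where $r\le c\sqrt\eps$, interior estimates also give
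\[
F_A-F_A(e)=O(r/\sqrt\eps)
\]
there, in the same norm, where $F_A(e)$ is the value at the node.

Now transplant $F_A$ to $\Sigma$. On each neck, cut off $F_A-F_A(e)$ between $r=2\eps^{3/5}$ and $r=\eps^{3/5}$. This creates an error $O(\eps^{1/10})$. Cut off the constant $F_A(e)$ with $\chi_e$ or $1-\chi_e$. This creates a multiple of $\eta_e$ with coefficient $O(1)$. By Proposition \ref{prop:approx}(2), the sum $F$ of the transplanted functions satisfies
\[
\mcp'(0)F-\sum\mu_j\eta_j=\eta+O(\eps^{1/10})
\]
with $\|F\|$ and the $\mu_j$ of size $O(1)$. A Neumann series gives an exact right inverse for \eqref{eq:linear}.

By Proposition \ref{prop:approx}(1) and (3), the contraction mapping theorem now gives a solution with $(F,\mu-d)$ in the image of this right inverse and of size $O(\rho)$. All the choices can be made to vary smoothly with $X$. Continuity then follows from the uniqueness of the fixed point and the compactness of the embeddings of H\"older spaces.
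\end{proof}

\subsection{Balancing}
For large $k$, let $t_k$ be the critical point of $G_k$ that tends to $t_*$. It does not depend on the set of caps. For a cap $i$ let $\delta_i$ be the value at $t_*$ of $\delta_N$ or $\delta_S$, according to whether $x_i=e_3$ or $x_i=-e_3$.

\begin{prop}\label{prop:balance}
For all large $k$ there are parameters $X_k\to X_*$ for which the graph of $\eps F$ is a smooth immersed integral surface $\Sigma_k$. They satisfy
\begin{equation}\label{eq:shift}
k\,(t_\pm-t_k)\longrightarrow\sum_{i\text{ on }S_\pm}\delta_i.
\end{equation}
\end{prop}
\begin{proof}
Cut the graph of $\eps F$ along the circles of radius $k^{-2}$ about the points $T^jx_\pm$ of $S_\pm$. This leaves one part for each conic and one for each sphere with its caps. Orient the two circles about $x_\pm$ as the boundary of the part belonging to $Q_0$. The integrals of the forms $\beta_K$ over them define vectors $\Phi_\pm\in\mathfrak{so}(3)^*=\R^3$. We claim that there are constants $c_\pm\neq0$ with
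\begin{equation}\label{eq:flux}
\Phi_\pm=c_\pm\,\eps^2\,\tau_\pm d'_\pm\;x_\pm\times e_3+O(\eps^2\rho).
\end{equation}

Near the circle the surface is the graph over $S_\pm$ of $\tilde f=f+O(\eps\rho)$. Let $\chi$ be a cutoff function that equals $1$ near the circle and $0$ within distance $k^{-2}/2$ of $x_\pm$. Apply \eqref{eq:noether} and Stokes' theorem to the graph of $\chi\tilde f$ over the disc. On this graph $\theta(K)=-K(\chi\tilde f)$. So, by \eqref{eq:LS}, $\Phi_\pm(K)$ is a fixed nonzero multiple of
\[
\int K(\chi f)\,(\Delta+5)(\chi f)+O(\eps^2\rho).
\]
Since $K$ is a Killing field, the integral is the flux through the circle of
\[
(Kf)\nabla f-\tfrac12(|\nabla f|^2-5f^2)K.
\]
This vector field has no divergence in the punctured disc, so the circle may be shrunk to $x_\pm$. Write $f=\eps_\pm\Gamma(\cdot,x_\pm)+f^{\rm reg}_\pm$. The term quadratic in $\Gamma$ vanishes by rotational symmetry, and the rest tends to $2\pi\eps_\pm Kf^{\rm reg}_\pm(x_\pm)$. By reflection symmetry, $\nabla f_\pm^{\rm reg}(x_\pm)$ points along the meridian. This proves \eqref{eq:flux}.

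The vectors $x_\pm\times e_3$ form a basis of $e_3^\perp$, because $\vartheta\ne\pi/2$. Write the component of $\Phi_++\Phi_-$ in $e_3^\perp$ as $\eps^2\sum_\pm c_\pm\mu'_\pm\,x_\pm\times e_3$. Then $\mu_\pm'=\tau_\pm d_\pm'+O(\rho)$. The continuous map
\[
X\mapsto\big(\mu_0,\ (\mu_e/k)_e,\ \mu'_+/k,\ \mu'_-/k\big)
\]
has as many components as there are parameters. By \eqref{eq:limits} it converges uniformly to a map with a nondegenerate zero at $X_*$. By Brouwer degree it has zeros $X_k\to X_*$.

It remains to show that $\mu_1,\mu_2,\mu_3$ vanish at $X_k$. The part belonging to $S_\pm$ is now integral, so $\beta_K$ is closed on it. The boundaries of the caps contribute nothing to Stokes' theorem. Indeed, along a circle $B={\rm const}$ the $y$-components of $E$, of $K$ and of the tangent vector are all bounded by a multiple of $B$, and hence so is $\beta_K$. Taking for $K$ the rotation about $e_3$ and using the $\Z_k$ symmetry gives $k\,e_3\cdot\Phi_\pm=0$. Therefore $\Phi_++\Phi_-=0$. Now \eqref{eq:noether}, on the part belonging to $Q_0$, gives
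\[
\sum_{j'=1}^3\mu_{j'}\int R^{-6}\theta(K_j)\,\eta_{j'}=0\qquad(j=1,2,3).
\]
The matrix of this system tends to the identity, so $\mu_1=\mu_2=\mu_3=0$. Thus $\mcp(F)=0$. The function $F$ is smooth by elliptic regularity, which applies up to the boundary by Lemma \ref{lem:bdry}.

Finally, $d'_\pm=O(\rho)$ at $X_k$, and $G_k'(t_\pm)=(G''(t_*)+o(1))(t_\pm-t_k)$. Substituting these and the limits of the $\tau_e$ into \eqref{eq:dprime} gives \eqref{eq:shift}.
\end{proof}

\section{Cones Over Connected Sums}\label{sec:embed}

\begin{prop}\label{prop:embed}
Fix $\delta>0$. If $k$ is large and the parameters $X_k$ satisfy \eqref{eq:arith}, then $\Sigma_k$ is embedded.
\end{prop}
\begin{proof}
Assign each half of a neck to the adjacent piece. Every point of $\Sigma_k$ is then within $O(\sqrt\eps)$ of its piece. By Lemmas \ref{lem:caps}, \ref{lem:QC} and \ref{lem:QQ}, two different pieces come this close only within $O(\sqrt\eps)$ of a node, or near the common boundary of $C$ and $\iota C$.

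Within distance $\eps^{2/5}$ of an open node, $\Sigma_k$ is a single graph $h=\eps\hat F(\xi)$, which is embedded. Outside the balls of half this radius, the part of $\Sigma_k$ assigned to one piece is $O(\eps^{1/5})$-close to it in $C^1$, so it does not meet itself. Two cases remain.

The first is a node of $Q_j$ on $S_\pm$ that is not open. Near it the two sheets are graphs of the form \eqref{eq:nodegraphs}, given by functions $f+O(\eps\rho)$. At a common point $z$ and $v$ would be $O(\eps)$. So the values at the node of $f|_{S_\pm}$ and $f|_{Q_j}$ would differ by $O(\eps\rho)$. Now $f|_{Q_j}/(k\eps)\to0$ there, because $\Lambda\to0$. The height of the node tends to $0$ or to $-t_*$. So by \eqref{eq:mean}, $f|_{S_\pm}/(k\eps)$ tends to $c_\nu P(t_*)P(0)$ or to $c_\nu P(t_*)^2$. Both are nonzero by Lemma \ref{lem:green}, so the sheets are disjoint.

The second is the common boundary of $C$ and $\iota C$. One sheet lies in $B\ge0$ and the other in $B\le0$, so only their boundary curves can meet. By \eqref{eq:bdry}, and because $\iota$ reverses $\theta$, these curves are
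\[
b=-\eps_i\,h_0+O(\eps\rho)\qquad\text{and}\qquad b=+\eps_{i'}h_0+O(\eps\rho).
\]
Here $i$ and $i'$ are the nodes of $C$ and $\iota C$, and $h_0$ is the boundary value of $H_i/B$. The ratios $\eps_i/\eps$ and $\eps_{i'}/\eps$ have the same nonzero limit, so it suffices to show that $h_0\ne0$. The function $H_i/B$ is a radial solution of a linear elliptic equation near the origin of $\R^4$. By the strong maximum principle on a small ball, it is either nowhere zero or identically zero there. In the second case $H_i$ would vanish on the whole cap, by uniqueness for its ODE. So $h_0\ne0$.
\end{proof}

Condition \eqref{eq:arith} cannot be read off from the limit of $X_k$. This is why there are two sets of caps of each size in \eqref{eq:sets}: they put the ring at slightly different heights.

\begin{thm}\label{thm:main}
There is an $n_0$ such that, for every $n\ge n_0$, some coassociative cone in $\R^7$ with an isolated singularity has link diffeomorphic to $\#_n(S^1\times S^2)$. Equivalently, $\#_n(S^1\times S^2)$ has a Lagrangian embedding in the nearly K\"ahler $S^6$.
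\end{thm}
\begin{proof}
Write $n=2k+m-3$ with $m\in\{1,2\}$. Apply Proposition \ref{prop:balance} to the two sets in \eqref{eq:sets} that consist of $m$ caps. By \eqref{eq:shift}, the two values of $k(t_++t_-)$ differ by $|\delta_N-\delta_S|+o(1)$, and $k(t_+-t_-)$ is bounded in both cases. So \eqref{eq:incline} gives $\sin\vartheta=(t_++t_-)/\sqrt3+o(1/k)$. Since
\[
\frac{\ed\omega}{\ed(\sqrt3\sin\vartheta)}=\frac{\tan\vartheta}{\pi(3+\cos^2\vartheta)},
\]
the two values of $k\,\omega(\vartheta)$ differ by $\delta_*+o(1)$. By Lemma \ref{lem:green}, $0<\delta_*<1$. Hence, for large $k$, at least one of the two sets satisfies \eqref{eq:arith} with $\delta=\frac13\min(\delta_*,1-\delta_*)$. For that set $\Sigma_k$ is embedded, by Proposition \ref{prop:embed}.

The interior of $\Sigma_k$ lies in $Y_0$. By Lemma \ref{lem:bdry}, its preimage $L\subset S^6$ is a closed, smooth, embedded Lagrangian. Since $L$ is oriented, so is $\Sigma_k$. The surface $\Sigma_k$ is connected and is made from $k+2$ spheres, $m$ discs and $2k+m$ necks. Its Euler characteristic is therefore $4-2k-m=1-n$.

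Since $\Sigma_k$ has a boundary, the circle bundle over its interior is trivial. So $L$ is obtained from $\Sigma_k\times S^1$ by collapsing the circles over $\partial\Sigma_k$, that is, $L\cong\partial(\Sigma_k\times D^2)$. But $\Sigma_k\times D^2$ is a $4$-ball with $n$ orientable $1$-handles attached, and its boundary is $\#_n(S^1\times S^2)$.
\end{proof}

For $n\ge2$ these links are neither prime nor Seifert fibered. By \cite{epstein} they have no foliation by circles. By \cite{neumann} they are not homeomorphic to the link of any normal complex surface singularity. In the presence of a continuous symmetry, nothing else can occur outside the Seifert class.

\begin{cor}\label{cor:sym}
Let $L$ be a closed connected $3$-manifold that is not Seifert fibered. If $L$ is the link of a coassociative cone with an isolated singularity that is invariant under a circle subgroup of $G_2$, then $L\cong\#_n(S^1\times S^2)$ for some $n\ge2$. All but finitely many $n$ occur.
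\end{cor}
\begin{proof}
The circle has a fixed point on $L$, since otherwise $L$ would be Seifert fibered. At that point it acts faithfully on $TS^6=TL\otimes\C$, through ${\rm SO}(3)\subset{\rm SU}(3)$. Its weights are therefore $(0,1,-1)$, and it is conjugate in $G_2$ to the circle of Section \ref{sec:circle}. So it acts freely on $L$ away from a nonempty union of fixed circles, and the quotient is an oriented surface with boundary. The last paragraph of the preceding proof then identifies $L$. The final assertion follows from the construction in Theorem \ref{thm:main}.
\end{proof}

The argument gives no explicit value for $n_0$, and it does not decide which small values of $n$ occur.

\begin{thebibliography}{99}

\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{epstein} D. B. A. Epstein, \emph{Periodic flows on three-manifolds}, Ann. of Math. \textbf{95} (1972), 66--82.

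\bibitem{el} S. H. Esfahani and Y. Li, \emph{On the Donaldson--Scaduto conjecture}, arXiv:2401.15432.

\bibitem{fox} D. Fox, \emph{Coassociative cones that are ruled by 2-planes}, arXiv:math/0511458.

\bibitem{geiges} H. Geiges, \emph{An Introduction to Contact Topology}, Cambridge University Press, 2008.

\bibitem{hl} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{hk} M. Haskins and N. Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. \textbf{167} (2007), 223--294.

\bibitem{hop} S. Heller, C. Ouyang and F. Pedit, \emph{Embedded special Legendrian surfaces in $\mathbb S^5$}, arXiv:2604.21521.

\bibitem{joyce} D. Joyce, \emph{${\rm U}(1)$-invariant special Lagrangian 3-folds. I. Nonsingular solutions}, Adv. Math. \textbf{192} (2005), 35--71.

\bibitem{kap} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017), 393--449.

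\bibitem{km} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, arXiv:2001.04240.

\bibitem{ky} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. \textbf{132} (2010), 257--295.

\bibitem{lo} H. B. Lawson and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. \textbf{139} (1977), 1--17.

\bibitem{lotay2r} J. D. Lotay, \emph{2-ruled calibrated 4-folds in $\R^7$ and $\R^8$}, J. London Math. Soc. \textbf{74} (2006), 219--243.

\bibitem{lotayruled} J. D. Lotay, \emph{Ruled Lagrangian submanifolds of the 6-sphere}, Trans. Amer. Math. Soc. \textbf{363} (2011), 2305--2339.

\bibitem{lotaystab} J. D. Lotay, \emph{Stability of coassociative conical singularities}, Comm. Anal. Geom. \textbf{20} (2012), 803--867.

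\bibitem{mashimo} K. Mashimo, \emph{Homogeneous totally real submanifolds of $S^6$}, Tsukuba J. Math. \textbf{9} (1985), 185--202.

\bibitem{neumann} W. D. Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. \textbf{268} (1981), 299--344.

\bibitem{dlmf} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\end{thebibliography}
\end{document}
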